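\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[mathcal]{eucal}
\usepackage[colorlinks,breaklinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\ch}{\mathbf{1}}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\cls}{cls}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\dv}{div}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
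\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{prob}[thm]{Problem}

\begin{document}

\title[Minimal and uniquely ergodic models]
{Uniformly recurrent subgroups, minimal models and uniquely ergodic models}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Glasner and Weiss used uniformly recurrent subgroups (URS's) to find an ergodic
action of the lamplighter group without a minimal model. We prove the following for
every countably infinite group $G$.
(i) An ergodic nonsingular action has a minimal model if and only if the support $W$
of its stabilizer distribution contains exactly one URS, and every member of $W$
contains a member of that URS.
(ii) Every such $W$ is precisely the set of stability groups of a minimal system.
When the subgroups have infinite index, one such system is a model for all
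nonsingular actions with stability groups in $W$.
(iii) An ergodic measure preserving action has a uniquely ergodic model if and only
if it is weakly contained in each of its invariant means. For free actions the model
can be made strictly ergodic. Thus the Jewett--Krieger theorem holds for free actions
of groups with property (T). It fails for nonabelian free groups, which answers a
question of Seward.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Throughout, $G$ is a countably infinite group. By a {\em $G$-system} we mean a compact
metric space on which $G$ acts by homeomorphisms. It is {\em free} when all the
stability groups $G_x$ are trivial, and {\em strictly ergodic} when it is both minimal
and uniquely ergodic. The set $\Scal(G)\subset\{0,1\}^G$ of subgroups of $G$ is a
$G$-system under conjugation. Its minimal subsystems are the {\em uniformly recurrent
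subgroups} (URS's) of Glasner and Weiss \cite{GW}, and its invariant probability
measures are the {\em invariant random subgroups} (IRS's) of \cite{AGV}.

A {\em nonsingular action} $(\Om,\mu)$ is a Borel action of $G$ on a standard Borel
space, with a quasi-invariant probability measure. We write p.m.p.\ when $\mu$ is
invariant. A $G$-system $X$ is a {\em model} of $(\Om,\mu)$ if some invariant conull
Borel subset of $\Om$ admits an equivariant Borel injection into $X$. We denote by
$W(\Om)\subset\Scal(G)$ the support of the distribution of $G_\om$. This set is closed
and invariant.

Weiss \cite{W12} proved that essentially free p.m.p.\ actions have minimal models.
Zucker \cite{Z} and Elek \cite{E2} constructed minimal systems which model all of them
at once, and Elek's system is free. Recently Hartman and Zimhoni \cite{HZ} found a
minimal model for each essentially free nonsingular action. Their model depends on the
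action, except within the class of stationary actions of a fixed random walk.

For non-free actions, Glasner and Weiss observed that the orbit closure of almost every
stability group must contain a unique URS if there is to be a minimal model. This led
to their lamplighter example \cite[Corollary 4.3 and Theorem 4.5]{GW}. They also
realized every URS as the stability system of a topologically transitive system. Matte
Bon and Tsankov \cite{MT}, and Elek \cite{E1} for finitely generated groups, then did
so with a minimal system. We treat models and realizations together by means of the
following notion.

\begin{defn}
A nonempty closed invariant set $W\subset\Scal(G)$ is {\em grounded} if it contains
exactly one URS $Z$, and every member of $W$ has a subgroup which belongs to $Z$.
\end{defn}

Our main result is that groundedness of $W(\Om)$ is necessary and sufficient for a
minimal model, and that the grounded sets are exactly the closed sets which occur as
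$\{G_x:x\in X\}$ with $X$ minimal (Theorems \ref{main} and \ref{models}).

It is then natural to ask for a strictly ergodic model. For free ergodic actions of
amenable groups one always exists, by the theorem of Jewett \cite{J} and Krieger
\cite{Kr} and its extension by Rosenthal and Weiss (see \cite{W25}). Seward
\cite[Question 5.4]{Q} asked whether uniquely ergodic models always exist for free
groups. We show that they do not (Theorem \ref{free-group}), and we determine, for every
$G$, which ergodic actions have one (Theorem \ref{ue}). We also determine which ergodic
actions have a strictly ergodic model, provided that the action is free, or has spectral
gap, or the group is amenable (Theorem \ref{se}). The remaining case is left open.

Section \ref{Sec1} contains the basic properties of grounded sets, and Section
\ref{Sec2} two lemmas on local rules. These are combined in Section \ref{Sec3} to prove
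the main result. Section \ref{Sec4} gives applications and shows that null sets cannot
be avoided. Invariant means enter in Section \ref{Sec5}, where Seward's question is
answered. Uniquely ergodic models are constructed in Section \ref{Sec6}, and strictly
ergodic ones in Section \ref{Sec7}.

\section{Grounded sets}\label{Sec1}

\begin{prop}\label{nec}
If $X$ is a minimal system, then $W_X=\cls\{G_x:x\in X\}$ is grounded. If $X$ is a model
of $(\Om,\mu)$, then $W(\Om)$ is grounded as well.
\end{prop}

\begin{proof}
Let $X_0$ be the dense set of continuity points of $x\mapsto G_x$. By
\cite[Proposition 1.2]{GW}, the set $Z=\cls\{G_x:x\in X_0\}$ is the only URS in $W_X$.
Given $x\in X$, choose $x_i\in X_0$ with $x_i\to x$ and $G_{x_i}\to H\in Z$. Each
$h\in H$ fixes $x_i$ for large $i$, so $H\subset G_x$. Since $Z$ is compact, the
property of containing a member of $Z$ passes to limits. Hence $W_X$ is grounded.

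Equivariant injections preserve stability groups, so $W(\Om)\subset W_X$. Finally, a
nonempty closed invariant subset of a grounded set is grounded.
\end{proof}

\begin{rmk}\label{finite}
Suppose that a grounded set $W$ has a member $K$ of finite index. Then $Z$ is the
conjugacy class of $K$. So all members of $W$ have finite index, and $W=Z$ is the set of
stability groups of the finite system $G/K$. In every other grounded set all members
have infinite index.
\end{rmk}

\begin{lem}\label{room}
Let $W$ be a grounded set of subgroups of infinite index, with URS $Z$. Let $K$ be a
subgroup containing a member of $Z$, let $Q\subset G$ be finite, and let $N\ge1$. There
is a finite set $T\subset G$ such that for every $L\in W$ one can find
$t_1,\dots,t_N\in T$ for which
\[
t_iLt_i^{-1}\cap Q\subset K\quad(1\le i\le N)
\]
and the sets $Qt_iL$ are pairwise disjoint.
\end{lem}

\begin{proof}
The set $O=\{L:L\cap Q\subset K\}$ is open and meets $Z$. Every orbit closure in $W$
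contains $Z$. By compactness there is a finite $T_0\subset G$ such that each member of
$W$ is conjugated into $O$ by an element of $T_0$.

Fix $L\in W$, and let $Y$ be the set of points of $G/L$ whose stability group lies in
$O$. Then $T_0^{-1}Y=G/L$, so $Y$ is infinite. We can therefore choose points
$t_iL\in Y$ one after another so that the sets $Qt_iL$ are disjoint. For fixed
$t_1,\dots,t_N$, the required conditions depend only on the intersection of $L$ with a
finite set. A second use of compactness gives $T$.
\end{proof}

\section{Local rules}\label{Sec2}

In this section $W$ is a grounded set of subgroups of infinite index, with URS $Z$. A
{\em $W$-space} is a standard Borel $G$-space all of whose stability groups lie in $W$.
A {\em window} is a finite symmetric subset of $G$ containing $e$.

For an alphabet $A$, the group acts on $A^G$ by $(gx)(h)=x(hg)$. A {\em labelling} is a
Borel map $c:\Om\to A$. It defines the equivariant map $\hat c:\Om\to A^G$,
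$\hat c(\om)(h)=c(h\om)$.

Given a window $F$, the {\em $F$-neighbours} of $\om$ are the points of
$F\om\setminus\{\om\}$. A labelling is {\em $F$-proper} if $F$-neighbours get different
symbols. A Borel graph of degree at most $d$ has a proper Borel colouring with $d+1$
colours \cite{KST}, so there is an $F$-proper labelling with $|F|$ symbols.

Given a window $J$, a set $S\subset\Om$ is {\em $J$-separated} if the sets $Js$,
$s\in S$, are pairwise disjoint. Going greedily through the colours of a $J^2$-proper
labelling, we find in every Borel set $B$ a Borel maximal $J$-separated subset $S$. It
satisfies $B\subset J^2S$.

\begin{defn}
A {\em rule} is a clopen set $U\subset A^G$, where $A$ is finite. The {\em defect} of a
labelling $c$ is $\Def_U(c)=\{\om:\hat c(\om)\notin U\}$. We say that $c$ {\em obeys}
$U$ if its defect is empty. The rule is {\em mendable} if there is a window $E$ with the
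following property: for every labelling $c$ of a $W$-space, some labelling which obeys
$U$ agrees with $c$ off $E\cdot\Def_U(c)$.
\end{defn}

Mendability plays here the part which strong irreducibility plays in \cite{GTWZ,Z,HZ},
and patching in \cite{E2}. Note that if $U$ depends only on the coordinates in a window
$E$, then changing $c$ on a set $\Delta$ changes its defect only within $E\Delta$.

The first lemma will control the stability groups.

\begin{lem}\label{layer}
Let $U\subset A^G$ be mendable, let $F$ be a window, and let $A'$ be a finite alphabet
with $|A'|\ge|F|$. Let $V$ be the set of pairs $(x,x')\in(A\times A')^G$ such that
$x\in U$ and, for some $K\in W$,
\begin{enumerate}
\item[(a)] $x(hg)=x(h)$ for all $h\in F$ and $g\in F\cap K$;
\item[(b)] $x'(g)\ne x'(e)$ for all $g\in F\setminus K$.
\end{enumerate}
Then $V$ is mendable. If $c$ obeys $U$ on a $W$-space and $c'$ is $F$-proper, then
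$(c,c')$ obeys $V$.
\end{lem}

\begin{proof}
At a point $\om$, condition (a) always holds with $K=G_\om$. So does (b), if $c'(\om)$
differs from the symbols at all $F$-neighbours of $\om$. This proves the last assertion.

Given any $(c,c')$, first mend $c$ to a labelling $c_1$ which obeys $U$, and put
$B=\Def_V(c_1,c')$. Both $B$ and $\{c_1\ne c\}$ lie in $E'\cdot\Def_V(c,c')$, for a
window $E'$ depending only on the rules.

Split $B$ into finitely many Borel sets, none containing two $F$-neighbours. Treat these
sets in turn, replacing $c'(\om)$ by the first symbol which no $F$-neighbour of $\om$
currently carries. At the end every point of $B$ differs from all its $F$-neighbours, so
$V$ holds on $B$. At a point $\om\notin B$ the subgroup $K$ which served before still
serves. Indeed, (a) is unaffected. In (b), either the symbol at $g\om$ is unchanged, or
$g\om\in B$ and its new symbol differs from $c'(\om)$.
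\end{proof}

The second lemma will give minimality. Planting a pattern along a sparse syndetic set
goes back to Weiss \cite{W12}. The device of choosing the lightest of many disjoint
positions appears in \cite{HZ}.

\begin{lem}\label{plant}
Let $V\subset A^G$ be mendable, let $C\subset A^G$ be clopen, and let $\ep>0$. Suppose
there is $y\in C$ such that $Gy\subset V$ and $G_y$ contains a member of $Z$. Then there
is a finite set $D\subset G$ such that, for every window $J\supset D$, the rule
\[
U=\{x\in V: tx\in C\text{ for some }t\in J^3\}
\]
has the following properties.
\begin{enumerate}
\item Let $c$ obey $V$ on a $W$-space carrying a Borel probability measure $\mu$. Then
there is a labelling $c'$ obeying $U$ with $\mu\{c'\ne c\}\le\ep$. Moreover
$\{c'\ne c\}\subset DS$ for some $J$-separated Borel set $S$.
\item $U$ is mendable.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E$ be a window which witnesses that $V$ is mendable, and on which $V$ and $C$
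depend. Put $Q=E^6$. Take $N\ge1/\ep$, let $T$ be given by Lemma \ref{room} for
$K=G_y$, and put $D=QT$. For a point $s$ of a $W$-space, let $(t_1(s),\dots,t_N(s))$ be
the first tuple in $T^N$ which serves for $L=G_s$. For a $J$-separated Borel set $S$ put
\[
P_i(S)=\{t_i(s)s:s\in S\}.
\]
The sets $Qt_i(s)s\subset Js$, for $s\in S$ and $i\le N$, are pairwise disjoint.

1.\ Let $c$ obey $V$ and let $P=P_i(S)$. We claim that some labelling $c'$ obeys $V$,
agrees with $c$ off $E^5P$, and satisfies $\hat c'(p)\in C$ for all $p\in P$.

Put $c_0(dp)=y(d)$ for $d\in E^3$ and $p\in P$, and $c_0=c$ elsewhere. This is well
defined: if $dp=d'p$, then $d^{-1}d'\in G_p\cap Q\subset G_y$, whence $y(d)=y(d')$. For
$k\in E^2$ the configurations $\hat c_0(kp)$ and $ky$ agree on $E$. Hence
$\Def_V(c_0)\subset E^4P\setminus E^2P$. Mending $c_0$ changes it only within
$E^5P\setminus EP$. The result $c'$ has $\hat c'(p)|_E=y|_E$, which proves the claim.

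2.\ For (1), let $S$ be a maximal $J$-separated Borel subset of $\Om$. The $N$ sets
$QP_i(S)$ are disjoint, so one of them has measure at most $\ep$. Apply step 1 with this
$i$. Since $\Om=J^2S$ and $T\subset J$, the set $J^3\om$ meets $P_i(S)$ for every $\om$.
So $c'$ obeys $U$.

3.\ For (2), let $c$ be arbitrary. Mend it to a labelling $c_1$ which obeys $V$, and put
$B=\Def_U(c_1)$. Let $S$ be a maximal $J$-separated Borel subset of $B$. Apply step 1 to
$c_1$ and $P_1(S)$, obtaining $c'$. As in step 2, $\hat c'(\om)\in U$ for $\om\in B$.

Suppose that $\hat c_1(\om')\in C$. Then $\om'\notin JS$, because $S\subset B$. Hence
$E\om'$ misses $E^5P_1(S)$, and $\hat c'(\om')\in C$. Thus no visit to $C$ has been
destroyed, and $U$ holds off $B$ as well. All changes were made within
$E'\cdot\Def_U(c)$, for a window $E'$ depending only on the rules.
\end{proof}

\begin{rmk}\label{cont}
Let $W=\{\{e\}\}$, and let $G$ act freely by homeomorphisms on a zero-dimensional
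separable metric space. There are then continuous $F$-proper labellings with $|F|$
symbols: partition the space into countably many clopen sets, none containing two
$F$-neighbours, and colour these greedily in turn. The functions $t_i(s)$ are constant.
All the other steps above consist of finitely many local operations. So on such spaces
both lemmas remain true if labellings are required to be continuous throughout,
including in the definition of mendability.
\end{rmk}

\section{Realizations of grounded sets and minimal models}\label{Sec3}

\begin{thm}\label{main}
Let $W\subset\Scal(G)$ be a nonempty closed invariant set of subgroups of infinite
index. The following are equivalent.
\begin{enumerate}
\item $W$ is grounded.
\item $W=\{G_x:x\in X\}$ for some minimal system $X$.
\item There is a minimal system $X$ on the Cantor set, with $W=\{G_x:x\in X\}$, which is
a model of every nonsingular action satisfying $W(\Om)\subset W$.
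\end{enumerate}
\end{thm}

\begin{proof}
Clearly (3) implies (2), and (2) implies (1) by Proposition \ref{nec}. Assume (1).

1.\ {\em The system.} Choose windows $F_n\nearrow G$. Put
$A_n=\{0,1\}^n\times\{1,\dots,|F_n|\}$ and $A=\prod_{n\ge1}A_n$. We call the $A_n$ the
{\em layers}, and regard rules involving the first $n$ layers as subsets of $A^G$. List
all clopen subsets of $A^G$ as $C_1,C_2,\dots$, with repetitions, so that $C_n$ involves
only the first $n$ layers.

Let $U_0$ be the trivial rule on a one-letter alphabet. Given the mendable rule
$U_{n-1}$, let $V_n$ be the rule obtained from Lemma \ref{layer} with $F=F_n$ and
$A'=A_n$. If the hypothesis of Lemma \ref{plant} holds for $V_n$ and $C_n$, apply that
lemma with $\ep=2^{-n}$ and any admissible window $J_n$, and call the resulting rule
$U_n$. Otherwise put $U_n=V_n$. The rules $U_n$ are mendable and decrease. Define
\[
X=\{x\in A^G: gx\in U_n\text{ for all }g\in G\text{ and }n\ge1\}.
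\]

2.\ {\em Stability groups lie in $W$.} Let $x\in X$. Let $K_n\in W$ witness that
$x\in V_n$, and let $K\in W$ be the limit of a subsequence. If $g\in K$, then
$g\in F_n\cap K_n$ for infinitely many $n$, and (a) gives $gx=x$. If $g\notin K$, then
$g\in F_n\setminus K_n$ for some $n$, and (b) gives $gx\ne x$. Thus $G_x=K$.

3.\ {\em Minimality.} Suppose that $x\in X\cap C_n$. By step 2, $G_x$ contains a member
of $Z$. So the first $n$ layers of $x$ form a point $y$ as required in Lemma
\ref{plant}. By the definition of $U_n$, every orbit in $X$ then meets $C_n$. Hence
every orbit in $X$ is dense.

4.\ {\em Models.} Let $W(\Om)\subset W$. After discarding an invariant null set, $\Om$
is a $W$-space. Fix a Borel injection $\beta:\Om\to\{0,1\}^\N$ and $F_n$-proper
labellings $\chi_n$ with $|F_n|$ symbols. Let $\beta|n$ denote the first $n$ digits of
$\beta$, and put $\ell_n=(\beta|n,\chi_n)$.

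We construct labellings $c^n:\Om\to A_1\times\dots\times A_n$ obeying $U_n$. If
$c^{n-1}$ obeys $U_{n-1}$, then $(c^{n-1},\ell_n)$ obeys $V_n$. By Lemma
\ref{plant}(1), we obtain $c^n$ by changing it on a set $\Delta_n$ with
$\mu(\Delta_n)\le2^{-n}$.

By the Borel--Cantelli lemma and nonsingularity, there is an invariant conull Borel set
$\Om_0$ each of whose points lies in finitely many $\Delta_n$. On $\Om_0$ the symbols in
each layer stabilize, and define a labelling $c:\Om_0\to A$. Each $U_n$ involves
finitely many coordinates and layers, so $\hat c(\Om_0)\subset X$. For $\om\in\Om_0$ and
all large $n$, the $n$-th layer of $c(\om)$ is $\ell_n(\om)$. Thus $c(\om)$ determines
$\beta(\om)$, and $\hat c$ is injective.

5.\ For $K\in W$, apply step 4 to $G/K$ with a probability measure charging every point.
We get a point of $X$ with stability group $K$. In particular $X$ is infinite. Being
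minimal and zero-dimensional, it is a Cantor set.
\end{proof}

\begin{thm}\label{models}
Let $(\Om,\mu)$ be a nonsingular action which is ergodic, or in which almost every orbit
is infinite. It has a minimal model if and only if $W(\Om)$ is grounded.
\end{thm}

\begin{proof}
Necessity is Proposition \ref{nec}. If almost every orbit is infinite and $W(\Om)$ is
grounded, then by Remark \ref{finite} its members have infinite index, and Theorem
\ref{main} applies. An ergodic action whose orbits are finite lives on a single orbit,
which is a minimal model.
\end{proof}

Taking $W=\{\{e\}\}$ in Theorem \ref{main} gives a common extension of the existence
theorems of \cite{W12,Z,E2,HZ}.

\begin{cor}
There is a single free minimal Cantor system which is a model of every essentially free
nonsingular action of $G$.
\end{cor}

Taking for $W$ a URS, we recover the realization of URS's by minimal systems for
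countable groups. (The systems of \cite{MT} have the further property that
$x\mapsto G_x$ is continuous, which we do not claim.)

\section{Applications and examples}\label{Sec4}

Joseph \cite{Jo} calls a group {\em allosteric} if it has a minimal, topologically free
action with an ergodic invariant measure for which the action is not essentially free.
He asks which groups are allosteric. The property can be read off from $\Scal(G)$.

\begin{cor}
$G$ is allosteric if and only if it has an IRS $\theta\ne\delta_{\{e\}}$ whose support
contains no URS other than $\{\{e\}\}$.
\end{cor}

\begin{proof}
A topologically free minimal system $X$ has $\{e\}\in W_X$. So $\{\{e\}\}$ is the only
URS in $W_X$, and the condition is necessary.

Conversely, $\supp\theta$ is grounded and contains $\{e\}$. By \cite{AGV}, $\theta$ is
the stabilizer distribution of a p.m.p.\ action. The model given by Theorem \ref{main}
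has a dense orbit with trivial stability groups, so it is topologically free. Some
ergodic component of its measure is not essentially free.
\end{proof}

\begin{exa}
Let the lamplighter group $\{1,-1\}\wr\Z$ act on $\{-1,0,1\}^\Z$ by sign changes and
shifts, as in \cite[Example 4.4]{GW}. Let $\theta$ be a nonatomic ergodic shift-invariant
measure on the subsets of $\Z$. Choose the zero set $I$ of $\om$ according to $\theta$,
and put independent fair signs elsewhere. This is an ergodic p.m.p.\ action, and almost
surely $G_\om=\bigoplus_I\{1,-1\}$. By Theorem \ref{models}, it has a minimal model if
and only if $\supp\theta$ contains a unique minimal subshift and every $I\in\supp\theta$
includes a member of that subshift.

Let $\D$ be the group of dyadic integers with Haar measure. Let $P\subset\D$ be closed,
nowhere dense and of positive measure, and let $\theta$ be the law of
$\{n:z+n\in P\}$. Gaps of any given length occur syndetically in these sets. So
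$\{\emptyset\}$ is the only minimal subshift in $\supp\theta$. In particular $\theta$ is
nonatomic, and there is a minimal model.

Now replace each set by its complement. The support is unchanged up to isomorphism, but
its only minimal subshift is $\{\Z\}$, and there is no minimal model. Thus the necessary
condition of \cite{GW} is not sufficient.
\end{exa}

The system in Theorem \ref{main} does not depend on the measure, but the embedding must.

\begin{prop}
For every minimal system $X$ with more than one point, there is a free minimal system
$Y$ which admits no equivariant Borel map to $X$.
\end{prop}

\begin{proof}
By \cite[Theorem 1.2]{GTWZ} there is a free minimal system $Y$ such that $Y\times X$ is
minimal. An equivariant Borel map $\pi:Y\to X$ would be continuous on some invariant
dense $G_\delta$ set $Y_0$. For $y\in Y_0$, the orbit closure of $(y,\pi(y))$ would then
meet $\{y\}\times X$ in a single point. This contradicts the minimality of $Y\times X$.
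\end{proof}

\section{Invariant means}\label{Sec5}

From now on $(\Om,\mu)$ is an ergodic p.m.p.\ action, and $\Mcal$ is the set of
$G$-invariant means on $L^\infty(\Om,\mu)$. Let $c$ be a labelling with a compact metric
alphabet $B$, and let $m\in\Mcal$. The {\em law} $m_c$ is the invariant probability
measure on $B^G$ given by $\int f\,dm_c=m(f\circ\hat c)$ for continuous $f$. Laws carry
the weak$^*$ topology.

\begin{defn}
The action satisfies {\rm (WC)} if, for every $m\in\Mcal$ and every labelling $c$ with a
finite alphabet, $\mu_c$ is a limit of laws $m_{c'}$, where $c'$ ranges over labellings
with the same alphabet.
\end{defn}

This says that $\mu$ is weakly contained, in the sense of Kechris \cite{Ke}, in every
$m\in\Mcal$.

A {\em flow} along a window $F$ is a family $\psi=(\psi_g)_{g\in F}$ of bounded real
measurable functions. Put
\[
\dv\psi=\sum_{g\in F}(\psi_g-\psi_g\circ g^{-1}),\qquad
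\partial_FS=\sum_{g\in F}\|\ch_S-\ch_S\circ g\|_1 .
\]
Then $\int u\dv\psi=\sum_g\int\psi_g\,(u-u\circ g)$, and $m(\dv\psi)=0$ for
$m\in\Mcal$. The action has {\em spectral gap} if the orthogonal complement of the
constants in $L^2$ has no almost invariant vectors. The following facts are standard;
for the third see \cite{Ro,Sc}.

\begin{lem}\label{means}
Let $h\in L^\infty$ be real.
\begin{enumerate}
\item If $m(h)<a$ for all $m\in\Mcal$, then $h\le a'+\dv\psi$ for some $a'<a$ and some
flow $\psi$.
\item If $\int_Sh\le a\mu(S)+C\partial_FS$ for all Borel sets $S$, then $m(h)\le a$ for
all $m\in\Mcal$.
\item If the action has spectral gap, then $\Mcal=\{\mu\}$.
\end{enumerate}
\end{lem}

\begin{proof}
The functional $h\mapsto\inf_\psi\operatorname{ess\,sup}(h-\dv\psi)$ is sublinear, and
the linear functionals below it are the invariant means. By the Hahn--Banach theorem it
equals $\max_m m(h)$. This gives (1).

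By Day's convexity argument, each $m\in\Mcal$ is the weak$^*$ limit of a net of
probability densities $p$ with $\|p-p\circ g\|_1\to0$ for all $g$. Integrating the
hypothesis of (2) over the level sets of $p$ gives
$\int hp\le a+C\sum_{g\in F}\|p-p\circ g\|_1$, and (2) follows. In (3) the unit vectors
$\sqrt p$ are almost invariant, so they tend to $1$.
\end{proof}

Let us call a model $X$ {\em uniform} if every $m\in\Mcal$ agrees with $\mu$ on $C(X)$.
A uniquely ergodic model is uniform. The next proposition is a converse.

\begin{prop}\label{uniform}
If $(\Om,\mu)$ has a zero-dimensional uniform model $X$, then it has a zero-dimensional
uniquely ergodic model $X'$. If $X$ is minimal, or free, then so is $X'$.
\end{prop}

\begin{proof}
Identify $\Om$ with $X$. Let $\Rcal$ be the algebra of Borel functions $X\to\Q$ which
have finite range and are locally constant at almost every point.

1.\ We claim that for $f\in\Rcal$ and $a>\int f\,d\mu$ there is a flow $\varphi$ with
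components in $\Rcal$ such that $f\le a+\dv\varphi$ a.e.

Increasing $f$ on a small clopen set, we may assume that it is locally constant. By
uniformity and Lemma \ref{means}(1), $f\le a-3\ep+\dv\psi$ for some $\ep>0$ and some
flow $\psi$ along a window $F$, bounded by $M$ say. Choose integers $R_k$ with
$\sum_k2M|F|/R_k<\ep$. Choose locally constant flows $\psi^k$, bounded by $M$, so close
to $\psi$ in measure that the clopen sets $N_k=\{f>a-2\ep+\dv\psi^k\}$ satisfy
$\mu(F^{R_k}N_k)<1/k$. Put
\[
u_k=\max_{0\le i\le R_k}(1-i/R_k)\ch_{F^iN_k}.
\]
Then $u_k$ is locally constant, $u_k=1$ on $N_k$, and $|u_k-u_k\circ g|\le1/R_k$ for
$g\in F$. For flows $\alpha,\alpha'$ bounded by $M$ it follows that
\[
\dv\big((1-u_k)\alpha+u_k\alpha'\big)\ge(1-u_k)\dv\alpha+u_k\dv\alpha'-2M|F|/R_k .
\]
Fix $n$. Put $\alpha^{n+1}=\psi$, and $\alpha^k=(1-u_k)\psi^k+u_k\alpha^{k+1}$ for
$k=n,\dots,1$. By downward induction,
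\[
f\le a-2\ep+\sum_{i=k}^n2M|F|/R_i+\dv\alpha^k .
\]
On the clopen set $\{u_k=0\}$, the flow $\alpha^1$ is locally constant and independent
of $n\ge k$. These sets cover almost all of $X$. Letting $n\to\infty$, we get a bounded
flow which is locally constant at almost every point and satisfies
$f\le a-\ep+\dv\varphi$. Rounding its values to a fine rational grid proves the claim.

2.\ By iterating the claim, we find a countable invariant $\Q$-subalgebra
$\Fcal\subset\Rcal$ which contains the indicators of clopen sets, and contains such a
flow for each $f\in\Fcal$ and each rational $a>\int f\,d\mu$. Let $X_0$ be an invariant
conull Borel set at whose points all members of $\Fcal$ are continuous and all these
inequalities hold. Put
\[
X'=\cls\{(x,(f(x))_{f\in\Fcal}):x\in X_0\}\subset X\times\prod_{f\in\Fcal}f(X).
\]
With the natural action, $X'$ is a zero-dimensional model. The members of $\Fcal$ extend
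to a dense subset of $C(X')$, and the inequalities persist by continuity. So every
invariant measure $\nu$ on $X'$ satisfies $\int f\,d\nu\le\int f\,d\mu$ for all
$f\in\Fcal$. Applying this to $\pm f$ gives unique ergodicity.

The projection $X'\to X$ is equivariant, so $X'$ is free if $X$ is. The fibres over
$X_0$ are singletons and their union is dense, so $X'$ is minimal if $X$ is.
\end{proof}

When $G$ is not amenable, invariant means can obstruct unique ergodicity even for free
actions.

\begin{thm}\label{free-group}
Every countable group with a quotient isomorphic to $\F_2$ has an essentially free
ergodic p.m.p.\ action which admits no uniquely ergodic model.
\end{thm}

\begin{proof}
Let $a,b\in G$ be lifts of the free generators. In the dyadic integers $\D$ put
\[
S_n=\{z: z\bmod 2^{2n+4}\in[0,2^n)\},\qquad S=\bigcup_{n\ge1}S_n .
\]
Then $S$ has measure at most $1/16$, and it is invariant under changing the lowest
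digit. Let $G$ act on $\D$ through $\F_2$ as follows: $az=z+1$, while $b$ fixes each
point of $S$ and changes the lowest digit of every other point. Let $\Om$ be the product
of this ergodic action with the Bernoulli shift $\{0,1\}^G$. It is ergodic and
essentially free.

Let $\mu_n$ be the normalized restriction of $\mu$ to $S_n\times\{0,1\}^G$. The set
$S_n$ is preserved by $b$, and $a$ moves a proportion $2^{-n}$ of it outside. Hence
$\|g\mu_n-\mu_n\|\to0$ for all $g\in G$. For a real function $f$ put
\[
q(f)=(f+f\circ a)^2+(f+f\circ b)^2-\tfrac12f^2 .
\]

Suppose that $f\in L^2$ vanishes off $S\times\{0,1\}^G$. We claim that
$\int q(f)\,d\mu\ge0$. Write $f=f'+f''$ with $f'\in L^2(\D)$ and $f''\perp L^2(\D)$. The
quadratic form $\int q$ splits accordingly. Since $f'\circ b=f'$, we have
$\int q(f')\ge0$. On $L^2(\D)^\perp$ the free group $\langle a,b\rangle$ acts by a
multiple of its regular representation, in which $a+a^{-1}+b+b^{-1}$ has norm $2\sqrt3$
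\cite{Kes}. So $\int q(f'')\ge(4-2\sqrt3-\frac12)\|f''\|_2^2\ge0$, proving the claim.

Apply the claim to the restriction of a bounded function $f$ to $S_n\times\{0,1\}^G$. By
almost invariance we get $\liminf_n\int q(f)\,d\mu_n\ge0$. In a uniquely ergodic model
the measures $\mu_n$ would converge weak$^*$ to $\mu$. We would then have
$\int q(f)\,d\mu\ge0$ for all continuous $f$, and hence for all $f\in L^2$. But the
function $f=(-1)^z$ has $\int q(f)\,d\mu\le\frac4{16}-\frac12<0$.
\end{proof}

\section{Uniquely ergodic models}\label{Sec6}

\begin{thm}\label{ue}
An ergodic p.m.p.\ action has a uniquely ergodic model if and only if it satisfies
{\rm (WC)}. The model can be taken zero-dimensional.
\end{thm}

Necessity is immediate. In a uniquely ergodic model, approximate $c$ in measure by a
labelling $c'$ whose level sets have null boundaries. Then $m_{c'}=\mu_{c'}$ for all
$m\in\Mcal$.

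For the rest of this section we assume (WC), and construct a uniform model. We will
repeatedly replace a labelling on the region where its statistics are wrong. The
difficulty is that a repair at one scale disturbs the other scales. We therefore keep a
separate labelling for each scale, and arrange that it nearly determines the labellings
of all earlier scales.

A {\em level} consists of a finite alphabet $B$, a window $E$, a function
$f:B^G\to[0,1]$ depending on the coordinates in $E$, a window $F\supset E^2$, and a
number $M\ge1$. Let $w$ be a $B$-labelling of any p.m.p.\ action. Consider the functions
$f\circ\hat w-\dv\varphi$, where $\varphi$ is a flow along $F$ bounded by $M$. They form
a weakly compact convex subset of $L^2$. Let $r(w)$ be its element of least norm. (This
is the total variation smoothing of Rudin, Osher and Fatemi \cite{ROF}, in dual form.)

Projections onto closed convex sets are continuous, so $r(w)$ depends continuously on
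$w$ in measure. By the variational inequality for the projection, a function
$r=f\circ\hat w-\dv\varphi$ of this form equals $r(w)$ if and only if
\begin{equation}\label{opt}
\varphi_g\,(r-r\circ g)=M\,|r-r\circ g|\quad\text{a.e., for all }g\in F .
\end{equation}
We then call $\varphi$ {\em optimal}. Condition \eqref{opt} lifts through factor maps.
So $r(w)$ is a measurable function of $\hat w$, and this function depends only on the
law of $w$.

Put $s(w)=\min_{g\in E}r(w)\circ g$. For a second labelling $z$ and $t>0$ define
\[
w\diamond_tz=\begin{cases}z&\text{on }\{s(w)>t\},\\ w&\text{elsewhere.}\end{cases}
\]

\begin{lem}\label{repair}
Let $w'=w\diamond_tz$. Modulo null sets:
\begin{enumerate}
\item $\mu\{w'\ne w\}\le t^{-1}\int f\circ\hat w$.
\item $\{r(w')>t\}\subset\{r(w)>t\}$.
\item If $f\circ\hat z\le t+\dv\psi$ for a flow $\psi$ along $F$ bounded by $M-1$, then
$r(w')\le t$.
\end{enumerate}
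\end{lem}

\begin{proof}
Write $r,r'$ for $r(w),r(w')$, and let $\varphi,\varphi'$ be optimal flows. Put
$H=\{r>t\}$. By \eqref{opt},
\begin{equation}\label{cut}
\int_Hr=\int_Hf\circ\hat w-M\partial_FH .
\end{equation}
As $\{w'\ne w\}\subset H$, this gives (1).

Let $T=\{r'>t\}\setminus H$. If $\om\notin H$, then $E\om$ misses $\{s(w)>t\}$. So
$f\circ\hat w'=f\circ\hat w$ on $T$. Suppose that $\om\in T$ and $g\om\notin T$, where
$g\in F$. Either $r'(g\om)\le t$, and then $\varphi'_g(\om)=M$; or $r(g\om)>t$, and then
$\varphi_g(\om)=-M$. In both cases $\varphi'_g(\om)\ge\varphi_g(\om)$. In the same way
the reverse inequality holds if $\om\notin T$ and $g\om\in T$. Therefore
\[
\int_T(r'-r)=-\sum_{g\in F}\int(\varphi'_g-\varphi_g)(\ch_T-\ch_T\circ g)\le0 .
\]
Since $r'>r$ on $T$, this set is null. This proves (2).

Let $H'=\{r'>t\}\subset H$. If $F\om\subset H'$, then $E\om\subset\{s(w)>t\}$, and so
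$f(\hat w'(\om))=f(\hat z(\om))$. The remaining points of $H'$ have measure at most
$\partial_FH'$. Using \eqref{cut} for $w'$, we get
\[
\int_{H'}r'\le\int_{H'}f\circ\hat z-(M-1)\partial_FH'\le t\mu(H').
\]
Hence $H'$ is null.
\end{proof}

The next lemma is the only place where (WC) is used.

\begin{lem}\label{ref}
Let $y:\Om\to B$ be a labelling with $B$ finite, let $\Ncal$ be a neighbourhood of
$\mu_y$, and let $0<\eta<1$. There are a level with alphabet $B$, a number $a>0$ and a
labelling $\rho:\Om\to B$ such that:
\begin{enumerate}
\item every invariant probability measure $\la$ on $B^G$ with $\int f\,d\la\le4a$ lies
in $\Ncal$;
\item $f\circ\hat\rho\le3a+\dv\psi$ for a flow $\psi$ along $F$ bounded by $M-1$;
\item $y\diamond_{3a}\rho$ differs from $y$ on a set of measure less than $\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose cylinder sets $C_1,\dots,C_p$ and $a>0$ such that $\Ncal$ contains all $\la$ with
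$\sum_i|\la(C_i)-\mu_y(C_i)|\le4ap$. Since $\mu_y$ is ergodic, there are convex
combinations $u_i$ of translates of $\ch_{C_i}$ such that
\[
f=\frac1p\sum_i|u_i-\mu_y(C_i)|\quad\text{satisfies}\quad\int f\,d\mu_y<a\eta .
\]
Let $E$ be a window on which $f$ depends. Then (1) holds, and (3) will follow from Lemma
\ref{repair}(1).

The $B$-labellings of $\Om$, modulo null sets, form a complete metric space under
$\mu\{\rho\ne\rho'\}$. On it the function $\rho\mapsto\int f\circ\hat\rho$ is continuous
and nonnegative. Ekeland's variational principle \cite{Ek} gives $\rho$ such that
\[
\int f\circ\hat\rho\le\int f\circ\hat\rho'+a\,\mu\{\rho\ne\rho'\}
\quad\text{for all }\rho'.
\]
Let $m\in\Mcal$. By (WC) there is a labelling $c$ with $m(f\circ\hat c)<a$. Take
$\rho'=c$ on a Borel set $S$, and $\rho'=\rho$ off $S$. We obtain
\[
\int_S(f\circ\hat\rho-f\circ\hat c)\le a\mu(S)+2\partial_ES .
\]
By Lemma \ref{means}(2), $m(f\circ\hat\rho)<2a$. Since $m$ was arbitrary, Lemma
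\ref{means}(1) gives (2) for sufficiently large $F$ and $M$.
\end{proof}

Define alphabets by $B_n=B_1\times\dots\times B_{n-1}\times\{0,1\}^n$. For a
$B_k$-labelling $x_k$ and $j<k$, let $x_{k,j}$ be its $B_j$-component. Suppose that for
each $j<n$ we are given a level with alphabet $B_j$. We write $f_j,r_j,s_j$ for the
associated functions, and $\diamond$ applied to $B_j$-labellings refers to that level.

\begin{defn}
An {\em $n$-tower} on a p.m.p.\ action consists of {\em thresholds} $t_j^k$ and
$B_j$-labellings $w_j^k$, for $j<k\le n$, and of $B_j$-labellings $x_j$, for $j\le n$,
such that almost everywhere:
\begin{enumerate}
\item[(T1)] $w_j^{j+1}=x_{j+1,j}$;
\item[(T2)] for $k<n$, $w_j^{k+1}=x_{k+1,j}$ on $\{s_j(w_j^k)>t_j^k\}$, and
$w_j^{k+1}=w_j^k$ on $\{s_j(w_j^k)<t_j^k\}$;
\item[(T3)] $x_j=w_j^n$ on $\{s_j(w_j^n)<t_j^n\}$.
\end{enumerate}
The tower is {\em generic} if $s_j(w_j^k)\ne t_j^k$ a.e.\ for all $j<k\le n$. It is
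{\em rigid} if moreover $s_j(w_j^n)<t_j^n$ a.e.\ for all $j<n$.
\end{defn}

\begin{lem}\label{rigid}
Let $\Tcal$ be a rigid $n$-tower on $\Om$, and let $\Ncal'$ be an open neighbourhood of
$\mu_{(x_1,\dots,x_n)}$. There are $\eta>0$ and a neighbourhood $\Ncal$ of $\mu_{x_n}$
with the following property. If an $n$-tower on $\Om$, with labellings $x'_j$, has
thresholds within $\eta$ of those of $\Tcal$, and if $m\in\Mcal$ satisfies
$m_{x'_n}\in\Ncal$, then $m_{(x'_1,\dots,x'_n)}\in\Ncal'$.
\end{lem}

\begin{proof}
Otherwise there is a sequence of towers and means which violate the conclusion, whose
thresholds converge to those of $\Tcal$, and for which the laws of $x'_n$ converge to
$\mu_{x_n}$. Adjoin to each tower an optimal flow for each of its labellings $w_j^k$.
The tower then becomes a single labelling with values in a fixed compact alphabet
$\mathbf B$. Let $\la$ be a limit point of the laws of these labellings under the given
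means.

On $\mathbf B^G$ the functions $f_j\circ\hat w_j^k-\dv\varphi$ are continuous. So
\eqref{opt} and (T1)--(T3) are closed conditions on the configuration and the thresholds
jointly. It follows that the coordinate labellings form an $n$-tower on
$(\mathbf B^G,\la)$. It has the thresholds of $\Tcal$, and its $n$-th labelling has law
$\mu_{x_n}$.

Go through the labellings in the order $w_j^{j+1},\dots,w_j^n,x_j$, for
$j=n-1,\dots,1$. We claim that each of them is the same measurable function of
$\hat x_n$ in this tower as in $\Tcal$. Indeed, once this is known for $w_j^k$, it holds
for $s_j(w_j^k)$, because $r_j$ is determined by the law. The inequalities in the
definition of rigidity then hold in both towers, and they determine the next labelling.

So the law of $(x_1,\dots,x_n)$ under $\la$ is $\mu_{(x_1,\dots,x_n)}$. But it is a
limit of laws outside $\Ncal'$, a contradiction.
\end{proof}

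\begin{proof}[Proof of sufficiency in Theorem \ref{ue}]
Fix a Borel injection $\beta:\Om\to\{0,1\}^\N$ and windows $F_n\nearrow G$. Each level
$j$ below will come from Lemma \ref{ref}, together with $a_j$ and $\rho_j$.

1.\ {\em Generated towers.} Thresholds will always be {\em ordered}, meaning that
$3a_j<t_j^{j+1}<\dots<t_j^n<4a_j$. A labelling $x_n$ and such thresholds {\em generate}
an $n$-tower on $\Om$. Namely, for $j=n-1,\dots,1$ put
\[
w_j^{j+1}=x_{j+1,j},\qquad w_j^{k+1}=w_j^k\diamond_{t_j^k}x_{k+1,j},\qquad
x_j=w_j^n\diamond_{t_j^n}\rho_j .
\]
By Lemma \ref{repair}(3), $r_j(x_j)\le t_j^n$. By Lemma \ref{repair}(2), the sets
$\{s_j(w_j^k)>t_j^k\}$ decrease as $k$ increases. Hence, for every $n'\le n$, the data
with indices at most $n'$ form an $n'$-tower.

At a generic tower, the generated labellings depend continuously in measure on $x_n$ and
the thresholds. For any $x_n$, an arbitrarily small change of thresholds makes the
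generated tower generic: choose them in the order in which they are used, avoiding
countably many values each time.

2.\ {\em The induction.} At stage $n$ we construct level $n$ and a generic generated
$n$-tower $\Tcal_n$ with $r_n(x_n)\le3a_n$. Put $y_1=\beta|1$. For $n\ge2$ put
\[
y_n=(\rho_1,\dots,\rho_{n-2},x_{n-1},\beta|n),
\]
where $x_{n-1}$ is taken from $\Tcal_{n-1}$. Extend the thresholds of $\Tcal_{n-1}$ to an
ordered family by choosing the numbers $t_j^n$. Let $\Tcal_n^0$ be the tower generated by
$y_n$.

This tower extends $\Tcal_{n-1}$. Indeed, by downward induction on $j$, the labelling
$w_j^n$ is the old $x_j$. It satisfies $r_j(x_j)<t_j^n$, so the final operation leaves
it unchanged. For the same reason $\Tcal_n^0$ is rigid.

Choose an open neighbourhood $\Ncal'_n$ of the law of $(x_1,\dots,x_{n-1},y_n)$, any two
members of which differ by less than $1/n$ on all sets depending on the coordinates in
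$F_n$. Lemma \ref{rigid} gives $\eta_n$ and $\Ncal_n$. Apply Lemma \ref{ref} to $y_n$
and $\Ncal_n$, obtaining level $n$, $a_n$ and $\rho_n$. Put
$x_n=y_n\diamond_{3a_n}\rho_n$, so that $r_n(x_n)\le3a_n$.

Move the thresholds by less than $2^{-n}\min_{k\le n}\eta_k$, keeping them ordered, so
that $x_n$ generates a generic tower $\Tcal_n$. By continuity, if the $\eta$ in Lemma
\ref{ref} and these moves are small enough, the labellings of $\Tcal_n$ and $\Tcal_n^0$
differ only on a set of measure less than $2^{-n}$.

3.\ {\em The limit.} As the stages proceed, every threshold converges, and every
labelling converges almost everywhere. From now on $x_j,w_j^k,t_j^k$ denote the limits.
Since $r_j$ is continuous in measure, $r_j(x_j)\le4a_j$ for all $j$. For the same
reason, the limit data with indices at most $n$ form an $n$-tower. Its thresholds are
within $\eta_n$ of those of $\Tcal_n^0$.

Let $m\in\Mcal$. Then $m(f_n\circ\hat x_n)=m(r_n(x_n))\le4a_n$. So $m_{x_n}\in\Ncal_n$,
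and hence $m_{(x_1,\dots,x_n)}\in\Ncal'_n$. This holds for all $n$, and also for
$m=\mu$. Therefore the labelling $x=(x_j)_{j\ge1}$ satisfies $m_x=\mu_x$.

Finally, $\mu\{x_n\ne y_n\}<2^{1-n}$. So for almost every $\om$, the last component of
$x_n(\om)$ is $\beta(\om)|n$ for all large $n$. Hence $\hat x$ is injective on an
invariant conull set. Thus $(\prod_jB_j)^G$ is a zero-dimensional uniform model, and
Proposition \ref{uniform} completes the proof.
\end{proof}

\section{Strictly ergodic models}\label{Sec7}

\begin{thm}\label{se}
Let $(\Om,\mu)$ be an ergodic p.m.p.\ action. If it has a strictly ergodic model, then
$W(\Om)$ is grounded and {\rm (WC)} holds. The converse is true in each of the following
cases.
\begin{enumerate}
\item $G$ is amenable.
\item The action has spectral gap. Here {\rm (WC)} is automatic.
\item The action is essentially free. Here $W(\Om)$ is automatically grounded.
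\end{enumerate}
\end{thm}

\begin{proof}
Necessity follows from Proposition \ref{nec} and Theorem \ref{ue}. For the converse we
may assume that almost every orbit is infinite.

1.\ Take the support of the measure in a uniquely ergodic model. By amenability each of
its subsystems carries an invariant measure, so it is minimal.

2.\ The model given by Theorem \ref{main} is uniform, by Lemma \ref{means}(3). Apply
Proposition \ref{uniform}.

3.\ By the first case we may assume that $G$ is not amenable. By Theorem \ref{ue} we may
take $\Om$ to be the set of points with trivial stability group in a zero-dimensional
uniquely ergodic system. A relatively clopen subset of $\Om$ lies, modulo null sets,
between two clopen subsets of that system which have nearly equal measure. So all means
in $\Mcal$ agree on it.

Carry out the proof of Theorem \ref{main} for $W=\{\{e\}\}$, with $\beta$ continuous. By
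Remark \ref{cont} the labellings $c^n$ can be taken continuous. By Lemma \ref{plant},
$\Delta_n\subset D_nS_n$, where $S_n$ is $J_n$-separated and we are free to choose $J_n$
after $D_n$. (If nothing is planted, take $S_n=\emptyset$.) We will arrange that
\begin{equation}\label{small}
m(\ch_{N_k})\le1/k\quad\text{for all }m\in\Mcal,\qquad
\text{where }N_k=\bigcup_{n\ge k}D_nS_n .
\end{equation}
The first $k-1$ layers of the limit labelling $c$ agree with $c^{k-1}$ off $N_k$. So
\eqref{small} implies $m_c=\mu_c$ for all $m\in\Mcal$. The free minimal model $X$ is
then uniform, and Proposition \ref{uniform} applies.

As $G$ is not amenable, there are increasing windows $\Theta_k$ with
$|\Theta_kI|\ge k|I|$ for every finite $I\subset G$. Call $\om$ and $\om'$
{\em $k$-linked} if $\om'\in\Theta_k^2\om$. Put $N_{k,n}=\bigcup_{i=k}^nD_iS_i$. We
choose the $J_n$, together with windows $L_n$, so that for all $k\le n$ the $k$-linked
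component of any point $\om$ in $N_{k,n}$ is contained in $L_n\om$.

Start with $L_0=\{e\}$. Given $L_{n-1}$ and $D_n$, take
\[
J_n\supset D_n^{-1}\Theta_n^2L_{n-1}\Theta_n^2D_n .
\]
Suppose that a $k$-linked chain goes from $D_ns$ to $D_ns'$, where $s,s'\in S_n$, with
all intermediate points in $N_{k,n-1}$. Then $s'\in J_ns$, so $s'=s$. Thus a component
of $N_{k,n}$ is either a component of $N_{k,n-1}$, or is contained in
$L_{n-1}\Theta_n^2D_ns$ for a single $s$. This provides $L_n$.

Let $T\subset N_{k,n}$ be Borel. Its $k$-linked components are finite, and their
$\Theta_k$-neighbourhoods are disjoint. Since the action is free and measure preserving,
$\mu(\Theta_kT)\ge k\mu(T)$. Letting $n\to\infty$ extends this to all Borel
$T\subset N_k$. So for every Borel set $S$,
\[
k\,\mu(N_k\cap S)\le\mu(\Theta_kS)\le\mu(S)+\partial_{\Theta_k}S .
\]
Now Lemma \ref{means}(2) gives \eqref{small}.
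\end{proof}

Ergodic actions of groups with property (T) have spectral gap, and so do Bernoulli
shifts of nonamenable groups. The second case of the theorem and its proof therefore
give the following.

\begin{cor}
If $G$ has property {\rm (T)}, an ergodic p.m.p.\ action has a strictly ergodic model if
and only if $W(\Om)$ is grounded. In particular every essentially free one has such a
model. Every nonamenable countable group has a free strictly ergodic action on the
Cantor set.
\end{cor}

We have not been able to dispense with the three alternatives in Theorem \ref{se}.

\begin{prob}
Does every ergodic p.m.p.\ action which has both a minimal model and a uniquely ergodic
model have a strictly ergodic model?
\end{prob}

\end{document}
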